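\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\Np}{N^{1,p}}
\newcommand{\setm}{\setminus}
\newcommand{\cp}{\operatorname{cap}_p}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essliminf}{ess\,lim\,inf}

\begin{document}

\title{The Wiener criterion for quasiminimizers\\ on $\R^n$ and metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
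\maketitle

\noindent{\small {\bf Abstract.}
For every $Q>1$ we characterize the boundary points that are regular for
$Q$-quasiminimizers of the $p$-energy, $1<p<\infty$. The result holds in $\R^n$
and in all complete metric spaces with a doubling measure supporting a
$p$-Poincar\'e inequality. The criterion is a Wiener integral along the level
sets of a $p$-harmonic Green function, with an explicit exponent depending on
$p$ and $Q$. It has been open whether a point can be regular for $p$-harmonic
functions without being regular for quasiminimizers. We show that regularity
does depend on $Q$, and that the Kellogg property fails for every $Q>1$, already
for the Dirichlet integral in $\R^3$.}

\medskip
\noindent{\small \emph{Key words and phrases}: boundary regularity, capacity,
Kellogg property, metric space, $p$-harmonic Green function, quasiminimizer,
Wiener criterion.}

\section{Introduction}

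Let $\Om\subset\R^n$ be bounded and open, $1<p<\infty$ and $Q\ge1$. A Sobolev
function $u$ is a \emph{$Q$-quasiminimizer} in $\Om$ if
\begin{equation}\label{eq-qmin}
 \int_{\varphi\ne0}|\nabla u|^p\,dx\le Q\int_{\varphi\ne0}|\nabla(u+\varphi)|^p\,dx
 \quad\text{for all }\varphi\in W^{1,p}_0(\Om).
\end{equation}
For $Q=1$ these are the $p$-harmonic functions. Giaquinta--Giusti~\cite{GG}
introduced quasiminimizers as a common framework for variational integrals and
elliptic equations with $p$-growth. They are H\"older continuous and satisfy
Harnack's inequality, but have neither an equation nor a comparison principle.
In metric spaces, $|\nabla u|$ is replaced by the minimal $p$-weak upper
gradient $g_u$, see Kinnunen--Shanmugalingam~\cite{KS}.

A point $x_0\in\partial\Om$ is \emph{$Q$-regular} if every $Q$-quasiminimizer
with continuous Sobolev boundary data attains these data at $x_0$. For $Q=1$
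and $p\le n$ this happens exactly when
\begin{equation}\label{eq-Wiener}
 \int_0^1\biggl(\frac{\cp(B_r\setm\Om,B_{2r})}{r^{n-p}}\biggr)^{1/(p-1)}
 \frac{dr}{r}=\infty,
 \qquad B_r=B(x_0,r),
\end{equation}
by the theorems of Wiener~\cite{Wi}, Maz'ya~\cite{Maz} and
Kilpel\"ainen--Mal\'y~\cite{KMa}. The corresponding question for $Q>1$ goes
back to Ziemer~\cite{Zi}.

Our starting point is the study of $p$-harmonic Green functions by
Bj\"orn--Bj\"orn--Eriksson-Bique--Zhou~\cite{BBEZ}. They showed that a
biLipschitz change of the metric can destroy both the uniqueness of Green
functions and the strong comparison principle. The class of quasiminimizers
survives such changes, and so does the growth of Green functions at the
singularity. It turns out that this growth is what is needed to describe the
$Q$-regular points. Throughout, $\al\ge1$ is the unique solution of
\begin{equation}\label{eq-alpha}
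 Q=\frac{\al^p}{1+p(\al-1)}.
\end{equation}
Thus $\al$ increases from $1$ to $\infty$ with $Q$, and $\al=Q+\sqrt{Q^2-Q}$
when $p=2$.

\begin{thm}\label{thm-main}
Let $X$ be a complete metric space with a doubling measure supporting a
$p$-Poincar\'e inequality, $1<p<\infty$. Let $\Om\subset X$ be a bounded open set
with $C_p(X\setm\Om)>0$, and let $x_0\in\partial\Om$ and $Q>1$.

If $C_p(\{x_0\})>0$, then $x_0$ is $Q$-regular. If $C_p(\{x_0\})=0$, then $x_0$ is
$Q$-regular if and only if
\begin{equation}\label{eq-main}
 \int_1^\infty C_p(\{G>t\}\setm\Om)^{\al/(p-1)}\,t^{\al-1}\,dt=\infty,
\end{equation}
where $G$ is any $p$-harmonic Green function with singularity at $x_0$ in any
bounded domain containing $x_0$.
\end{thm}

\begin{remark}
In unweighted $\R^n$, condition \eqref{eq-main} reads
\begin{alignat}{2}
 \int_0^1\biggl(\frac{C_p(B_r\setm\Om)}{r^{n-p}}\biggr)^{\al/(p-1)}\frac{dr}{r}
   &=\infty &\quad&\text{if }p<n,\label{eq-Rn}\\
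 \int_0^{1/2}C_n(B_r\setm\Om)^{\al/(n-1)}\Bigl(\log\frac1r\Bigr)^{\al-1}\frac{dr}{r}
   &=\infty &&\text{if }p=n.\nonumber
\end{alignat}
A point of zero capacity is regular for \emph{all} quasiminimizers if and only
if \eqref{eq-main} holds for every $\al>1$. The criterion is biLipschitz
invariant by Lemma~\ref{lem-series}. Hence so is $Q$-regularity for each fixed
$Q>1$, although the class of $Q$-quasiminimizers is not. The sufficiency part of
the proof also covers $Q=1$.
\end{remark}

The $1$-irregular boundary points form a set of capacity zero. This is the
Kellogg property. A.~Bj\"orn~\cite{AB} proved a weak version for
quasiminimizers, in which the exceptional set depends on the function. The full
version has remained open, and it is false.

\begin{thm}\label{thm-ex}
Consider unweighted $\R^n$ and $1<p<n$.
\begin{enumerate}
\item[\rm(a)] For each $Q_0\ge1$ there is a bounded domain with a boundary point
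which is $Q$-regular if and only if $Q\le Q_0$.
\item[\rm(b)] There are a bounded domain $\Om$ and a compact set
$K\subset\partial\Om$ with $C_p(K)>0$ such that every point of $\partial\Om$ is
$1$-regular, while no point of $K$ is $Q$-regular for any $Q>1$.
\end{enumerate}
\end{thm}

Earlier work has mostly concerned sufficient conditions. The first one is due
to Ziemer~\cite{Zi} and was extended to metric spaces by J.~Bj\"orn~\cite{JB02}.
Conditions of power type were found by DiBenedetto--Gianazza~\cite{DG} and,
building on Martio~\cite{Mar}, by J.~Bj\"orn~\cite{JB16}. The latter paper is the
closest to ours. It shows that \eqref{eq-Wiener}, with the exponent $1/(p-1)$
replaced by $\al/(p-1)+\eps$ for some $\eps>0$, implies $Q$-regularity in $\R^n$.
It also shows that the exponent in the underlying potential estimate is optimal,
but this does not produce an irregular point. The known necessary conditions,
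in \cite{KMa} and J.~Bj\"orn~\cite{JB09}, do not depend on $Q$. To our knowledge,
there has been no example of a $1$-regular point which is not $Q$-regular.

The main new part of Theorem~\ref{thm-main} is thus the necessity. The number
$Q$ in \eqref{eq-alpha} is the quasiminimizing constant of $t^\al$ on $(0,1)$, see
Bj\"orn--Bj\"orn~\cite{BBpower}. The $\al$th power of a capacitary potential is
therefore the extremal function on a single scale. The difficulty is to combine
infinitely many scales, since sums and minima do not preserve the
quasiminimizing constant, cf.\ Bj\"orn--Bj\"orn--Korte~\cite{BBK}. Instead we
minimize one nonconvex functional, in which the power is measured from a base
level that rises slowly with $\log G$. A calculation modelled on Picone's
inequality shows that the minimizer is a quasisuperminimizer with exactly the
constant $Q$. The iteration of Kilpel\"ainen--Mal\'y~\cite{KMa} then shows that it
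keeps returning to the base level.

Sections~\ref{sect-N} and~\ref{sect-qmin} collect the facts we need about
Newtonian spaces, quasiminimizers and Green functions. The sufficiency in
Theorem~\ref{thm-main} is proved in Section~\ref{sect-reg} and the necessity in
Section~\ref{sect-irreg}. Theorem~\ref{thm-ex} is proved in Section~\ref{sect-ex}.

\section{Newtonian spaces and capacities}\label{sect-N}

\emph{From now on, $X$, $\Om$, $x_0$ and $p$ are as in Theorem~\ref{thm-main}, the
measure is denoted by $\mu$, and $Q\ge1$. We fix
$0<R<\frac18\operatorname{diam}X$ and write $B_r=B(x_0,r)$.}

\medskip

We follow the terminology of Bj\"orn--Bj\"orn~\cite{BBbook}. The Newtonian space
$\Np(X)$ has the norm $(\int(|u|^p+g_u^p)\,d\mu)^{1/p}$, where $g_u$ is the minimal
$p$-weak upper gradient. For open $U$, the space $\Np_0(U)$ consists of the
functions in $\Np(X)$ vanishing outside $U$. The capacities are
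\[
 C_p(A)=\inf_{u\in\Np(X)}\|u\|^p_{\Np(X)}
 \quad\text{and}\quad
 \cp(A,U)=\inf_{u\in\Np_0(U)}\int g_u^p\,d\mu,
\]
both infima being taken over $u\ge1$ on $A$. Inequalities between Newtonian
functions are understood quasieverywhere (q.e.), that is, outside a set of zero
capacity. Constants in $\lesssim$ and $\simeq$ may depend on $X$, $p$, $Q$, $x_0$
and $R$. We put
\[
 p'=\frac p{p-1}\quad\text{and}\quad\be=(p-1)\Bigl(1-\frac1\al\Bigr),
 \quad\text{so that}\quad Q=\frac{\al^{p-1}}{1+\be}.
\]

The following standard facts can be found in \cite[Chapters~2, 5 and~6]{BBbook},
and the compactness in Haj\l asz--Koskela~\cite[Section~8]{HK}.

\begin{enumerate}
\item[(N1)] $g_u=g_v$ a.e.\ in $\{u=v\}$. If $\Phi\in C^1$ and the $f_i$ are bounded
Newtonian functions, then differentiation along curves gives
$g_{\Phi(f_1,\dots,f_N)}\le\sum_i|\partial_i\Phi|g_{f_i}$ a.e., with equality when $N=1$.
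\item[(N2)] If $U$ is bounded and $C_p(X\setm U)>0$, then
$\int|u|^p\,d\mu\le C_U\int g_u^p\,d\mu$ for $u\in\Np_0(U)$. Moreover, there is
$\kappa>1$ such that for $0<r\le R$ and $u\in\Np_0(B_r)$,
\begin{equation}\label{eq-Sob}
 \biggl(\fint_{B_r}|u|^{p\kappa}\,d\mu\biggr)^{1/\kappa}\lesssim r^p\fint_{B_r}g_u^p\,d\mu.
\end{equation}
\item[(N3)] If $U$ is bounded, then every bounded sequence in $\Np_0(U)$ has a
subsequence $u_j$ converging a.e.\ to some $u\in\Np_0(U)$, such that $g_{u_j}$
converges weakly in $L^p$ to some $g\ge g_u$ and convex combinations of the $u_j$
converge to $u$ q.e. In particular, obstacle problems are solvable.
\item[(N4)] $C_p(A)\simeq\cp(A,B_R)$ for $A\subset B_{R/2}$, and
$\cp(B_r,B_\rho)\to\cp(\{x_0\},B_\rho)$ as $r\to0$. If $C_p(\{x_0\})=0$, then there are
Lipschitz functions with values in $[0,1]$, equal to $1$ near $x_0$, with
arbitrarily small supports and $\Np$-norms.
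\end{enumerate}

\section{Quasiminimizers and Green functions}\label{sect-qmin}

\begin{deff}
A function $u\in\Np_{\rm loc}(U)$ is a \emph{$Q$-quasiminimizer} in $U$ if
\[
 \int_{\varphi\ne0}g_u^p\,d\mu\le Q\int_{\varphi\ne0}g_{u+\varphi}^p\,d\mu
 \quad\text{for all }\varphi\in\Np_0(U).
\]
It is a \emph{$Q$-quasisuperminimizer} (\emph{$Q$-quasisubminimizer}) if this holds
for all such $\varphi\ge0$ ($\varphi\le0$). We drop ``$Q$-quasi'' when $Q=1$.

The point $x_0$ is \emph{$Q$-regular} if $\lim_{\Om\ni x\to x_0}u(x)=f(x_0)$ whenever
$f\in\Np(X)$ is continuous and $u$ is a continuous $Q$-quasiminimizer in $\Om$ with
$u-f\in\Np_0(\Om)$.
\end{deff}

A function is a $Q$-quasiminimizer if and only if it has both one-sided
properties. If $v$ is a $Q$-quasisuperminimizer in $U$ and $(z-v)_+\in\Np_0(U)$,
then testing with $(z-v)_+$ gives
\begin{equation}\label{eq-trunc}
 \int_D g_{\min\{z,v\}}^p\,d\mu\le Q\int_D g_z^p\,d\mu
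 \quad\text{for measurable }D\supset\{z>v\}.
\end{equation}

We use the following results from Kinnunen--Shanmugalingam~\cite{KS},
Bj\"orn--Marola~\cite{BM} and Kinnunen--Martio~\cite{KM}. Quasiminimizers have
continuous representatives. A quasisuperminimizer $v$ coincides q.e.\ with its
lower semicontinuous regularization $\essliminf_{y\to x}v(y)$. We always choose
this representative, so that $\inf$ and $\essinf$ agree on open sets. If $v$ is a
$Q$-quasisubminimizer in $B(x,r)$, $r\le R$, then for every $s>0$,
\begin{equation}\label{eq-sup}
 \esssup_{B(x,r/2)}v\le C_s\biggl(\fint_{B(x,r)}v_+^s\,d\mu\biggr)^{1/s}.
\end{equation}
There are $s_0>0$ and $\Lambda\ge8$ such that if $v\ge0$ is a
$Q$-quasisuperminimizer in $B_{\Lambda r}$, $\Lambda r\le R$, then
\begin{equation}\label{eq-wH}
 \biggl(\fint_{B_{4r}}v^{s_0}\,d\mu\biggr)^{1/s_0}\lesssim\inf_{B_{4r}}v.
\end{equation}

A \emph{Green function} in a bounded domain is a positive superharmonic function
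which is $p$-harmonic away from its singularity $x_0$, has zero Sobolev boundary
values and is suitably normalized, see \cite{BBEZ}. Only its size matters here. Let
\[
 \omega(r)=\biggl(\frac{r^p}{\mu(B_r)}\biggr)^{1/(p-1)}
 \quad\text{and}\quad
 \Gamma(r)=\int_r^R\omega(\rho)\,\frac{d\rho}{\rho}.
\]
By Bj\"orn--Bj\"orn--Lehrb\"ack~\cite[(1.7) and Theorem~7.1]{BBL},
\begin{equation}\label{eq-cap}
 \cp(B_r,B_\rho)\simeq(\Gamma(r)-\Gamma(\rho))^{1-p}\quad\text{if }0<2r\le\rho\le R.
\end{equation}
Moreover, if $C_p(\{x_0\})=0$, then $\Gamma(0+)=\infty$ and every Green function
satisfies $G(x)\simeq\Gamma(d(x,x_0))$ near $x_0$, with constants that may depend on
its domain.

Assume that $C_p(\{x_0\})=0$. Doubling gives $\Gamma(r/2)\lesssim\Gamma(r)$ for
$r\le R/2$. We can therefore fix $L\ge4$ so large that the radii defined by
\[
 r_0=R/2\quad\text{and}\quad\Gamma(r_k)=L^k\Gamma(r_0)
\]
satisfy $\Lambda r_k\le r_{k-1}$ and $\Gamma(2r_k)\ge2\Gamma(r_{k-1})$ for $k\ge1$. Write
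$B^k=B_{r_k}$. Then \eqref{eq-cap} gives
\begin{equation}\label{eq-capk}
 \cp(B_{2r_k},B^{k-1})\simeq\cp(B^k,B_R)\simeq L^{-k(p-1)}.
\end{equation}
By doubling, we also have for every dyadic sequence $\rho_i=2^{-i}\rho$ and all $k\ge0$,
\begin{equation}\label{eq-dyadic}
 \sum_{r_{k+1}<\rho_i\le r_k}\omega(\rho_i)\lesssim\Gamma(r_{k+1})\simeq L^k.
\end{equation}

\begin{lem}\label{lem-series}
Assume that $C_p(\{x_0\})=0$ and let $W_k=L^k\cp(B^k\setm\Om,B_R)^{1/(p-1)}$. Then
\eqref{eq-main} is equivalent to $\sum_kW_k^\al=\infty$, and also to
\[
 \int_0^{R/2}C_p(B_r\setm\Om)^{\al/(p-1)}\,\Gamma(r)^{\al-1}\omega(r)\,\frac{dr}{r}=\infty.
\]
\end{lem}

\begin{proof}
There is $j$ such that $B^{k+j}\subset\{G>t\}\subset B^{k-j}$ whenever $k$ is large and
$L^k\le t\le L^{k+1}$. Split \eqref{eq-main} at the points $L^k$ and the last integral
at the points $r_k$, and use (N4) and the monotonicity of the capacity.
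\end{proof}

\section{Regular boundary points}\label{sect-reg}

As in Martio~\cite{Mar} and J.~Bj\"orn~\cite{JB16}, we reduce the basic potential
estimate to one dimension. The following lemma gives it with no loss in the
exponent.

\begin{lem}\label{lem-1D}
Let $F$ be continuous and nondecreasing on $[0,1]$, with $F(0)=0$. Assume that
\[
 F(t)\le Q\int_0^t\phi'(s)^p\,dF(s)
\]
whenever $0<t\le1$ and $\phi\in C^1((0,t])$ is an increasing Lipschitz function with
$\phi(0+)=0$ and $\phi(t)=t$. Then $F(t)\ge(p'\al)^{1-p}\,t^{1+\be}F(1)$.
\end{lem}

\begin{proof}
By H\"older's inequality, $F(t)+\de t$ also satisfies the assumption for every
$\de>0$. We may thus assume that $F(t)\ge\de t$. Let
\[
 \Psi(t)=\int_0^t\biggl(\frac{s}{F(s)}\biggr)^{1/(p-1)}ds
 \quad\text{and}\quad
 z(t)=\frac{\Psi(t)}{t\Psi'(t)}.
\]
Integration by parts gives $\int_0^t(\Psi')^p\,dF=p\Psi(t)-(p-1)t\Psi'(t)$. Since
$F(t)=t\Psi'(t)^{1-p}$, the assumption for $\phi=t\Psi/\Psi(t)$ becomes
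\[
 z(t)^p\le Q\bigl(1+p(z(t)-1)\bigr).
\]
Hence $1/p'\le z\le\al$, by \eqref{eq-alpha}. The upper bound implies that
$\Psi(t)\le t^{1/\al}\Psi(1)\le\al t^{1/\al}\Psi'(1)$. The lower bound then yields
$\Psi'(t)\le p'\al\,t^{1/\al-1}\Psi'(1)$, which is the claim.
\end{proof}

\begin{prop}\label{prop-pot}
Let $0<\Lambda r\le\rho\le R$ and let $v\in\Np(B_\rho)$ be a nonnegative
$Q$-quasisuperminimizer in $B_\rho$. If $v\ge t>0$ q.e.\ on $K\subset B_r$, then
\[
 \inf_{B_r}v\gtrsim t\biggl(\frac{\cp(K,B_\rho)}{\cp(B_{2r},B_\rho)}\biggr)^{\al/(p-1)}.
\]
\end{prop}

\begin{proof}
We may assume that $t=1$. Let $u$ minimize the $p$-energy among the functions in
$\Np_0(B_\rho)$ that are $\le v$ in $B_\rho$ and $\ge1$ on $K$. By truncation we may
take $0\le u\le1$. If $z\in\Np_0(B_\rho)$ and $z\ge u$, then $\min\{z,v\}$ is a
competitor. So \eqref{eq-trunc}, with $D=\{z>u\}$, shows that $u$ is a
$Q$-quasisuperminimizer in $B_\rho$. It is also a subminimizer in
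$B_\rho\setm\overline{B_r}$.

Apply \eqref{eq-sup} in the balls $B(x,r)$ with $x\in B_{3r}\setm B_{2r}$, and then
\eqref{eq-wH}. This gives a number $T\lesssim\inf_{B_r}v$ such that $u\le T$ q.e.\ in
$B_{3r}\setm B_{2r}$. Replacing $u$ by $\min\{u,T\}$ outside $B_{2r}$ produces a
competitor, so $u\le T$ q.e.\ outside $B_{2r}$, by minimality and (N2). If $T\ge1$
we are done, so assume that $T<1$.

Let $F(s)=\int_{u<s}g_u^p\,d\mu$. It is continuous by (N1), and
$F(1)\ge\cp(K,B_\rho)$. If $0<s\le1$ and $z\in\Np_0(B_\rho)$ equals $u$ on $\{u\ge s\}$,
then
\begin{equation}\label{eq-F}
 F(s)\le Q\int_{u<s}g_z^p\,d\mu.
\end{equation}
Indeed, use the quasisuperminimizing property on $\{z>u\}$ and the competitor
$\min\{z,u\}$ on $\{z<u\}$. Taking $z=\phi(u)$ on $\{u<s\}$ shows that
Lemma~\ref{lem-1D} applies to $F$. For $T<s\le1$ we can also take $z=sP+(u-s)_+$,
where $0\le P\le1$ is admissible for $\cp(B_{2r},B_\rho)$. Hence
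\[
 s^{1+\be}\cp(K,B_\rho)\lesssim F(s)\le Qs^p\cp(B_{2r},B_\rho).
\]
Since $p-1-\be=(p-1)/\al$, letting $s\to T$ completes the proof.
\end{proof}

\begin{proof}[Proof of the regularity statements in Theorem~\ref{thm-main}]
Put
\[
 c_k=\biggl(\frac{\cp(B_{r_k}\setm\Om,B_{r_{k-1}})}{\cp(B_{2r_k},B_{r_{k-1}})}\biggr)^{\al/(p-1)}.
\]
If $C_p(\{x_0\})=0$ and \eqref{eq-main} holds, then $c_k\gtrsim W_k^\al$ by
\eqref{eq-capk}, and $\sum_kc_k=\infty$. If $C_p(\{x_0\})>0$, we instead use (N4) to
choose $r_k\le r_{k-1}/\Lambda$ inductively so small that $c_k\gtrsim1$.

Let $u$ and $f$ be as in the definition of regularity, extend $u$ by $f$ outside
$\Om$, and let $t<f(x_0)$. For large $k$ we have $f\ge t$ in $B_{r_k}$. Then
$v=\min\{u,t\}$ is a $Q$-quasisuperminimizer in $B_{r_k}$, because competitors can be
truncated at $t$, after which they differ from $v$ only in $\Om\cap\{u<t\}$. By
\eqref{eq-sup}, the numbers $m_k=\inf_{B_{r_k}}v\le t$ are finite for large $k$.
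Proposition~\ref{prop-pot}, applied to $v-m_{k-1}$ and $K=B_{r_k}\setm\Om$, gives
\[
 m_k-m_{k-1}\gtrsim c_k(t-m_{k-1}).
\]
As $\sum_kc_k=\infty$, this forces $m_k\to t$. Thus
$\liminf_{\Om\ni x\to x_0}u(x)\ge f(x_0)$, and the same argument applies to $-u$.
\end{proof}

Two further consequences will be needed in the next section.

\begin{cor}\label{cor-growth}
Assume that $C_p(\{x_0\})=0$ and $k\ge1$. Let $v\in\Np(B^{k-1})$ be a nonnegative
$Q$-quasisuperminimizer in $B^{k-1}$. Then
\begin{alignat}{2}
 \inf_{B^i}v&\lesssim L^{\al(i-j)}\inf_{B^j}v&\quad&\text{if }i\ge j\ge k,\label{eq-growth}\\
 \fint_{B_r}v^s\,d\mu&\le C_s\Bigl(\inf_{B_r}v\Bigr)^s
   &&\text{if }r\le r_k\text{ and }0\le s<\kappa(p-1)/\al.\label{eq-Ls}
\end{alignat}
\end{cor}

\begin{proof}
For \eqref{eq-growth}, use Proposition~\ref{prop-pot} with $K=B^i$, $r=r_j$ and
$\rho=r_{j-1}$, together with \eqref{eq-capk}. Next take $K=B_r\cap\{v>t\}$ and
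$\rho=\Lambda r$. By \eqref{eq-Sob},
\[
 \frac{\mu(K)}{\mu(B_r)}
 \lesssim\biggl(\frac{\cp(K,B_{\Lambda r})}{\cp(B_{2r},B_{\Lambda r})}\biggr)^{\kappa}
 \lesssim\biggl(\frac{\inf_{B_r}v}{t}\biggr)^{\kappa(p-1)/\al},
\]
and \eqref{eq-Ls} follows by integration.
\end{proof}

\section{Irregular boundary points}\label{sect-irreg}

\emph{In this section we assume that $Q>1$, that $C_p(\{x_0\})=0$ and that
$\sum_kW_k^\al<\infty$.} In particular, $\be>0$. The main step is the following result.

\begin{thm}\label{thm-w}
There are $k_0\ge1$, $b_0>0$ and a function $w$, with $w-b_0\in\Np_0(B_R)$ and
$b_0\le w\le1$, such that $w$ is a $Q$-quasisuperminimizer in $B_R$,
\[
 w=1\ \text{ q.e.\ on }B^{k_0}\setm\Om
 \quad\text{and}\quad
 \essliminf_{x\to x_0}w(x)\le\tfrac14.
\]
\end{thm}

We start with a version of the iteration in Kilpel\"ainen--Mal\'y~\cite{KMa}, which
needs no equation. Fix $\lambda>0$ so small that
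\[
 \gamma:=(1+\lambda)(p-1)\le\kappa(p-1-\lambda).
\]
Note that $\gamma<\kappa(p-1)$.

\begin{lem}\label{lem-KM}
Let $\rho_i=2^{-i}\rho$, where $\rho\le R$, and let $u\in\Np(B_\rho)$ be nonnegative and
bounded. Assume that there are numbers $\nu_i\ge0$ such that
\begin{equation}\label{eq-KM}
 \int f'(u)g_u^p\eta^p\,d\mu\le p\int f(u)\eta^{p-1}g_u^{p-1}g_\eta\,d\mu+\nu_i
\end{equation}
for all Lipschitz $0\le\eta\le1$ with compact support in $B_{\rho_i}$, and all
$f(t)=1-(1+(t-l)_+/\de)^{-\lambda}$ with $l,\de>0$. Then for every $J\ge1$,
\[
 \essinf_{B_{\rho_J}}u\lesssim\biggl(\fint_{B_\rho}u^\gamma\,d\mu\biggr)^{1/\gamma}
 +\sum_{i=0}^{J-1}\omega(\rho_i)\nu_i^{1/(p-1)}.
\]
\end{lem}

\begin{proof}
We may assume that $u\not\equiv0$. Write $d_i=\omega(\rho_i)\nu_i^{1/(p-1)}$. With
$0<\theta<1$ to be chosen, let
\begin{align*}
 l_0&=\de_0=\biggl(\frac1\theta\fint_{B_\rho}u^\gamma\,d\mu\biggr)^{1/\gamma}+\theta^{1/(1-p)}d_0,\\
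 l_{i+1}&=l_i+\de_i,\qquad\de_{i+1}=\tfrac12\de_i+\theta^{1/(1-p)}d_{i+1}.
\end{align*}
Put $z_i=(u-l_i)_+/\de_i$ and $A_i=\fint_{B_{\rho_i}}\chi_{\{z_i>0\}}(1+z_i)^\gamma\,d\mu$.
Then $A_0\le\theta$ and $(d_i/\de_i)^{p-1}\le\theta$.

Take $\eta=1$ on $B_{\rho_{i+1}}$ with $g_\eta\lesssim1/\rho_i$. By \eqref{eq-KM} and Young's
inequality,
\[
 \int(1+z_i)^{-1-\lambda}g_{z_i}^p\eta^p\,d\mu
 \lesssim\int_{z_i>0}(1+z_i)^\gamma g_\eta^p\,d\mu+\de_i^{1-p}\nu_i.
\]
So \eqref{eq-Sob}, applied to $\eta y$ with $y=(1+z_i)^{(p-1-\lambda)/p}-1$, gives
\[
 \fint_{B_{\rho_{i+1}}}y^{p\kappa}\,d\mu\lesssim\bigl(A_i+(d_i/\de_i)^{p-1}\bigr)^\kappa.
\]
Where $z_{i+1}>0$ we have $z_i>1$, and thus
$(1+z_{i+1})^\gamma\lesssim(1+z_i)^\gamma\lesssim y^{p\kappa}$. Hence
$A_{i+1}\le C(A_i+\theta)^\kappa$, with $C$ independent of $\theta$. Choose $\theta$ so that
$C(2\theta)^\kappa\le\theta$. Then $A_J\le\theta<1$ by induction, so $u\le l_J$ on a subset
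of $B_{\rho_J}$ of positive measure. Finally,
$l_J\le3\de_0+2\theta^{1/(1-p)}\sum_{1\le i<J}d_i$.
\end{proof}

We now construct $w$. It depends on a small $0<\eps<\frac14$, which is fixed only in
the proof of Lemma~\ref{lem-return}, and on $k_0=k_0(\eps)$. \emph{All comparison
constants are independent of $\eps$ and $k_0$.} Let
\[
 E=B^{k_0}\setm\Om\quad\text{and}\quad e_k=L^k\cp(E\cap B^k,B_R)^{1/(p-1)},\quad k\ge0.
\]
Then $e_k=W_k$ for $k\ge k_0$, and $e_k=L^{k-k_0}W_{k_0}$ for $k<k_0$. Hence
$\sum_ke_k^\al\to0$ as $k_0\to\infty$. For $\tau\ge0$, define
\[
 b(\tau)=\frac\eps8e^{-\eps^2\tau}+\sum_{k=0}^\infty\Bigl(\frac{e_k}{\eps^2}\Bigr)^\al e^{-\eps^2|\tau-k|},
 \qquad m(\tau)=\eps\int_0^\tau b(t)\,dt,\qquad\psi=m+b.
\]
We have
\begin{equation}\label{eq-b}
 |b'|\le\eps^2b\quad\text{and}\quad e_k\le\eps^2b(k)^{1/\al}.
\end{equation}
Thus $m\pm b$ are increasing, and $b(\tau)\to0$ as $\tau\to\infty$. Choose $k_0$ so large that
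\begin{equation}\label{eq-k0}
 b_0:=b(0)\le\eps,\qquad m(\infty)\le\tfrac14\quad\text{and}\quad\cp(E,B_R)\le\eps^p.
\end{equation}

We regard $b$, $m$ and $\psi$ as continuous functions on $X$, by composing them with
\[
 \tau(x)=\log_L\frac{\Gamma(\min\{d(x,x_0),r_0\})}{\Gamma(r_0)}.
\]
So $\tau$ is essentially the logarithm of the Green function, and
$B^k=\{\tau>k\}$. Let
\[
 \ell(x)=\frac{C\omega(r)}{r\Gamma(r)}\chi_{B^0}(x),\quad\text{where }r=d(x,x_0),
\]
with $C$ so large that $g_\tau\le\ell$. Since $\mu(B_r)(\omega(r)/r)^p=\omega(r)$, we have
\begin{equation}\label{eq-ell}
 \int_{(B_r\setm B_{r/2})\setm B^{j+1}}v\,\ell^p\,d\mu
 \lesssim L^{-jp}\omega(r)\fint_{B_r}v\,d\mu
 \quad\text{if }v\ge0\text{ and }r_{j+1}<r\le r_j.
\end{equation}
Together with \eqref{eq-dyadic}, this shows that $\int\ell^p\,d\mu\lesssim1$. As
$g_m\le\eps b\ell$ and $g_b\le\eps^2b\ell$, it follows that $m$ and $b-b_0$ belong to
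$\Np_0(B_R)$.

By Young's inequality, there is $C_0=C_0(p,\be)$ such that
$5p\xi^{p-1}\zeta\le\frac12\be\xi^p+C_0\zeta^p$ for all $\xi,\zeta\ge0$. Let
\[
 \mathcal K=\{z:z-\psi\in\Np_0(B_R),\ z\ge\psi,\text{ and }z\ge1\text{ on }E\},
\]
and for $z\in\mathcal K$ let
\begin{align*}
 \mathcal J(z)&=\int(z-m)^{p/\al-p}g_z^p\,d\mu-\int S(z)\,d\mu,\\
 S(z)&=pC_0\eps^pb\,\ell^p\int_b^{\min\{z,1\}-m}t^{p/\al-2}\,dt.
\end{align*}
As $b\le t\le1$ in the last integral, we have $0\le S(z)\le\al C_0\eps^p\ell^p$.

If $P\ge0$ is almost optimal for $\cp(E,B_R)$, then $z=m+\max\{b,P^\al\}\in\mathcal K$ and
$(z-m)^{1/\al-1}g_z\le\al g_P+2\eps\ell$. Hence $\inf\mathcal J\lesssim\eps^p$, by
\eqref{eq-k0}. Truncation at $1$ does not increase $\mathcal J$, and
$(z-m)^{p/\al-p}\ge1$ when $z\le1$. So there is a minimizing sequence $z_j\le1$ with
$\int g_{z_j}^p\,d\mu\lesssim\eps^p$. Let $w\in\mathcal K$ and $g\ge g_w$ be the limits given
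by (N3). Away from $x_0$, the weights $(z_j-m)^{1/\al-1}$ are uniformly bounded and
converge a.e. Thus $(z_j-m)^{1/\al-1}g_{z_j}$ converges weakly there to
$(w-m)^{1/\al-1}g$. The terms $\int S(z_j)\,d\mu$ converge by dominated convergence.
Therefore $w$ minimizes $\mathcal J$ over $\mathcal K$. It satisfies $b_0\le\psi\le w\le1$
and, by (N2),
\begin{equation}\label{eq-start}
 \int_{B_R}w^p\,d\mu\lesssim\eps^p.
\end{equation}

Set
\[
 h=w-m\ge b\quad\text{and}\quad\sigma=C_0\eps^pb\,h^{p-2}\ell^p.
\]
The choice of $C_0$, with $\xi=g_w$ and $\zeta=\eps h\ell$, gives
\begin{equation}\label{eq-Young}
 \frac{5p\eps b\ell}{h}\,g_w^{p-1}\le\frac{\be b}{2h^2}\,g_w^p+\sigma.
\end{equation}
This inequality will absorb all terms caused by the variation of the base level $m$.

Call a bounded nonnegative $\phi\in\Np_0(B_R)$ a \emph{test function} if, on the set
$\{\phi>0\}$, the function $h$ is bounded away from zero and
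$\phi=\Phi(w,f_1,\dots,f_N)$ for some $\Phi\in C^1$ and bounded $f_i\in\Np(B_R)$. We
denote the partial derivatives of $\Phi$ by $\phi_w$ and $\phi_{f_i}$, and let
\[
 \DD^\pm\phi=\int_{\phi>0}\biggl[\pm\Bigl(\phi_w+\frac{\be\phi}{h}\Bigr)g_w^p
 +\Bigl(\sum_i|\phi_{f_i}|g_{f_i}+\frac{p\,g_m\phi}{h}\Bigr)g_w^{p-1}
 \mp\sigma^\pm\phi\biggr]\,d\mu,
\]
where $\sigma^+=\sigma\chi_{\{w<1\}}$ and $\sigma^-=\sigma$. The next lemma replaces the
Euler--Lagrange equation.

\begin{lem}\label{lem-EL}
Let $\phi^+$ and $\phi^-$ be test functions. Assume that $\phi^+\ge\phi^-$ on $E$, and that
$w-\psi$ is bounded away from zero on $\{\phi^->0\}$. Then
$\DD^+\phi^++\DD^-\phi^-\ge0$.
\end{lem}

\begin{proof}
Let $\varkappa=p-p/\al<p$. For small $t>0$ we have
$w_t:=w+th^\varkappa(\phi^+-\phi^-)\in\mathcal K$, and so $\mathcal J(w_t)\ge\mathcal J(w)$. By
(N1), $g_{w_t}\le g_w+t(Y^++Y^-)$ a.e., where $Y^\pm=0$ on $\{\phi^\pm=0\}$ and otherwise
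\[
 Y^\pm=h^\varkappa\biggl[\pm\Bigl(\phi^\pm_w+\frac{\varkappa\phi^\pm}{h}\Bigr)g_w
 +\sum_i|\phi^\pm_{f_i}|g_{f_i}+\frac{\varkappa g_m\phi^\pm}{h}\biggr].
\]
Insert this bound into the first term of $\mathcal J(w_t)$ and differentiate at $t=0$,
using dominated convergence. The derivative of the integrand is
\[
 ph^{-\varkappa}g_w^{p-1}(Y^++Y^-)-\frac\varkappa h(\phi^+-\phi^-)g_w^p.
\]
The right derivative of $S(w_t)$ at $t=0$ is at least $p(\sigma^+\phi^+-\sigma^-\phi^-)$.
Since $(p-1)\varkappa=p\be$, the claim follows after division by $p$.
\end{proof}

We shall raise $w$ relative to the slightly higher base level $\tilde m=m+\frac12b$.
Let $\tilde h=w-\tilde m$. Then
\[
 \tfrac12h\le\tilde h\le1,\qquad g_{\tilde m}\le2\eps b\ell
 \quad\text{and}\quad\frac1h+\frac{b}{2h^2}\le\frac1{\tilde h}.
\]
Suppose that $\phi=\Phi(w,\tilde m,z)$ is a test function with
$|\phi_{\tilde m}|\le(p-1)\phi/\tilde h$. The terms in $\DD^+\phi$ containing $g_m$ and
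$g_{\tilde m}$ add up to at most $5p\eps b\ell g_w^{p-1}\phi/h$, and they vanish a.e.\ on
$\{w=1\}$. Hence \eqref{eq-Young} gives
\begin{equation}\label{eq-raise}
 \DD^+\phi\le\int_{\phi>0}\biggl[\Bigl(\phi_w+\frac{\be\phi}{\tilde h}\Bigr)g_w^p
 +|\phi_z|g_w^{p-1}g_z\biggr]\,d\mu.
\end{equation}
We will combine this with Young's inequality in the form
\begin{equation}\label{eq-Young2}
 pq^{p-1}g_w^{p-1}g_z\le\frac{p-1}\al q^pg_w^p+\al^{p-1}g_z^p,\qquad q\ge0.
\end{equation}

\begin{lem}\label{lem-super}
The function $w$ is a $Q$-quasisuperminimizer in $B_R$.
\end{lem}

\begin{proof}
Let $0\le\varphi\in\Np_0(B_R)$ and $z=w+\varphi$. Since $g_w=0$ a.e.\ on $\{w=1\}$, we may
truncate and assume that $z\le1$. Suppose first that $\varphi=0$ near $x_0$. Let
\[
 q=\frac{z-\tilde m}{\tilde h}\ge1\quad\text{and}\quad
 \phi=(q^p-1)\tilde h=\frac{(z-\tilde m)^p}{(w-\tilde m)^{p-1}}-(w-\tilde m).
\]
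This is a test function with $\{\phi>0\}=\{\varphi>0\}$. We have $\phi_w=-(p-1)q^p-1$,
$\phi_z=pq^{p-1}$ and
\[
 0\le\phi_{\tilde m}=(p-1)q^p-pq^{p-1}+1\le(p-1)(q^p-1)=(p-1)\phi/\tilde h.
\]
Moreover, $\phi_w+\be\phi/\tilde h=-(p-1)q^p/\al-(1+\be)$. So Lemma~\ref{lem-EL} with
$\phi^-=0$, \eqref{eq-raise} and \eqref{eq-Young2} yield
\[
 0\le\DD^+\phi\le\int_{\varphi>0}\bigl(\al^{p-1}g_z^p-(1+\be)g_w^p\bigr)\,d\mu.
\]
This is the required inequality, since $Q=\al^{p-1}/(1+\be)$.

For general $\varphi$, apply this to $(\varphi-\zeta_j)_+$, where $0\le\zeta_j\le1$, $\zeta_j=1$
near $x_0$, and $\zeta_j\to0$ a.e.\ and in $\Np(X)$. Then use Fatou's lemma.
\end{proof}

From now on $w$ is lower semicontinuously regularized in $B_R$.

\begin{lem}\label{lem-return}
If $\eps$ is sufficiently small, then $w(x_0)\le m(\infty)$.
\end{lem}

\begin{proof}
Assume that $w(x_0)>m(\infty)=\psi(x_0)$. Then $h$ is bounded away from zero in $B_R$,
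and the relatively closed contact set $Z=\{x\in B_R:w(x)=\psi(x)\}$ does not contain
$x_0$. Let $k\ge2$ be the smallest index for which $Z\cap B^k=\varnothing$. Put
\[
 a=m(k-2)-b(k-2),\qquad v=w-a,\qquad u=v^{1/\al}\quad\text{and}\quad M_j=\inf_{B^j}u.
\]
As $m-b$ is increasing, $v\ge h+b>0$ in $B^{k-2}$. Hence Corollary~\ref{cor-growth}
applies to $v$, with $k-1$ in place of $k$. Also,
\begin{equation}\label{eq-lower}
 M_j^\al\ge\psi(j)-a\ge b(j)+m(j)-m(k)\quad\text{for }j\ge k.
\end{equation}
We shall show that $M_j$ grows too slowly for this to hold.

\emph{Step 1. The initial level.}
If $k>2$, then $Z$ meets $B^{k-1}\setm B^k$, and so
$\inf_{B^{k-1}}v\le\psi(k)-a\lesssim b(k)$, by \eqref{eq-b}. If $k=2$, then
\eqref{eq-start} gives $\inf_{B^1}v\lesssim\eps\lesssim b(2)$. In both cases,
\eqref{eq-growth} and \eqref{eq-Ls} show that
\begin{equation}\label{eq-init}
 \biggl(\fint_{B^k}u^\gamma\,d\mu\biggr)^{1/\gamma}\lesssim M_k\lesssim b(k)^{1/\al}.
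\end{equation}

\emph{Step 2. An inequality for $u$.}
Let $j\ge k$, let $0\le\eta\le1$ be Lipschitz with compact support in $B^j$, and let $f$
be as in Lemma~\ref{lem-KM}. Let $0\le P\le1$ be admissible for $\cp(E\cap B^j,B_R)$. We
use Lemma~\ref{lem-EL} with
\[
 \phi^-=v^{-\be}f(u)\eta^p\quad\text{and}\quad\phi^+=2^\be P^p\tilde h^{1-p}.
\]
On $E\cap B^j$ we have $v\ge\frac12$, and thus $\phi^-\le2^\be\le\phi^+$. The lower
semicontinuous function $w-\psi$ has a positive minimum on the support of $\eta$. So the
lemma applies.

By \eqref{eq-raise} with $z=P$ and \eqref{eq-Young2} with $q=P/\tilde h$,
\[
 \DD^+\phi^+\le2^\be\al^{p-1}\int g_P^p\,d\mu.
\]
Since $v^{-\be}g_w^{p-1}=\al^{p-1}g_u^{p-1}$, we also have
\begin{align*}
 \DD^-\phi^-={}&\al^{p-1}\int\bigl(pf(u)\eta^{p-1}g_u^{p-1}g_\eta-f'(u)g_u^p\eta^p\bigr)\,d\mu\\
 &+\int\biggl[\be\Bigl(\frac1v-\frac1h\Bigr)g_w^p+\frac{p\,g_m}{h}g_w^{p-1}+\sigma\biggr]\phi^-\,d\mu.
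\end{align*}
Here $1/h-1/v\ge1/h-1/(h+b)\ge b/(2h^2)$. So the expression in square brackets is at
most $2\sigma$, by \eqref{eq-Young}. Taking the infimum over $P$, we conclude that
\eqref{eq-KM} holds for $\eta$, with the last term replaced by
\[
 \nu^{(j)}:=C\int_{B^j}\sigma v^{-\be}\,d\mu+C\cp(E\cap B^j,B_R).
\]

\emph{Step 3. The size of $\nu^{(j)}$.}
Let $\vartheta=\min\{1,(p-1)/\al\}$ and $s=(p-1)/\al-\vartheta\ge0$. As $b\le h\le v$,
\[
 \sigma v^{-\be}\le C_0\eps^p\frac bh\,h^{(p-1)/\al}\ell^p\le C_0\eps^pb^\vartheta v^s\ell^p.
\]
Let $i\ge j$. Split $B^i\setm B^{i+1}$ into dyadic annuli and use \eqref{eq-ell},
\eqref{eq-Ls} and \eqref{eq-dyadic}. This gives
\[
 \int_{B^i\setm B^{i+1}}b^\vartheta v^s\ell^p\,d\mu\lesssim b(i)^\vartheta M_{i+1}^{\al s}L^{-i(p-1)}.
\]
By \eqref{eq-growth}, $M_{i+1}\lesssim L^{i-j}M_j$. By \eqref{eq-b} and \eqref{eq-lower},
$b(i)\le2^{i-j}M_j^\al$. The right-hand side is therefore
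\[
 \lesssim M_j^{p-1}L^{-j(p-1)}(2L^{-\al})^{\vartheta(i-j)},
\]
which is summable over $i\ge j$, since $L\ge4$. Using \eqref{eq-b} for the capacity term,
we obtain
\begin{equation}\label{eq-mass}
 L^j(\nu^{(j)})^{1/(p-1)}\lesssim\eps^{p'}M_j+\eps^2b(j)^{1/\al}.
\end{equation}

\emph{Step 4. Conclusion.}
Fix $0<c<\min\{1,p'-1\}$ and let $N=\lfloor\eps^{-1-c}\rfloor\le\eps^{-2}$. Then
$b\simeq b(k)$ on $[k,k+N]$, by \eqref{eq-b}. Apply Lemma~\ref{lem-KM} with $\rho=r_k$, with
$\nu_i=\nu^{(j)}$ when $r_{j+1}<\rho_i\le r_j$, and with the smallest $J$ for which
$\rho_J\le r_{k+N}$. By \eqref{eq-init}, \eqref{eq-dyadic}, \eqref{eq-mass} and the
monotonicity of $M_j$,
\[
 M_{k+N}\lesssim b(k)^{1/\al}+N\eps^{p'}M_{k+N}+N\eps^2b(k)^{1/\al}.
\]
Since $N\eps^{p'}\to0$ as $\eps\to0$, we get $M_{k+N}^\al\lesssim b(k)$ for small $\eps$. On the
other hand, \eqref{eq-lower} gives
\[
 M_{k+N}^\al\ge\eps\int_k^{k+N}b(t)\,dt\gtrsim\eps^{-c}b(k).
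\]
The comparison constants do not depend on $\eps$, $k_0$ or $k$. This is a contradiction
when $\eps$ is small.
\end{proof}

Lemmas~\ref{lem-super} and~\ref{lem-return}, together with \eqref{eq-k0}, prove
Theorem~\ref{thm-w}.

\begin{proof}[Proof of the necessity in Theorem~\ref{thm-main}]
Assume that $C_p(\{x_0\})=0$ and that \eqref{eq-main} fails. By Lemma~\ref{lem-series},
Theorem~\ref{thm-w} provides us with $w$, $b_0$ and $k_0$. Let $0\le f\le1$ be a Lipschitz
function supported in $B^{k_0}$ with $f(x_0)=1$. Then $f\le w$ q.e.\ in $X\setm\Om$.

Let $H$ minimize the $p$-energy subject to $H-f\in\Np_0(\Om)$. Then $H\ge0$, $H$ is a
subminimizer in $X\setm\overline{B^{k_0}}$, and $\|H\|_{L^p(X)}\le C_\Om\|f\|_{\Np(X)}$. By
(N4) and \eqref{eq-sup}, we can therefore choose $f$ so that $H\le b_0=w$ outside $B_R$.

Now let $u$ minimize the $p$-energy subject to $u-f\in\Np_0(\Om)$ and $u\le\min\{H,w\}$. The
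function $\min\{H,w\}$ is itself admissible, so $u$ exists. It is clearly a subminimizer
in $\Om$. Let $0\le\varphi\in\Np_0(\Om)$, $z=u+\varphi$ and $D=\{\varphi>0\}$. Then
$\min\{z,H,w\}$ is admissible and $(\min\{z,H\}-w)_+\in\Np_0(B_R)$. Using
\eqref{eq-trunc}, first for $w$ and then for the minimizer $H$, we get
\[
 \int_Dg_u^p\,d\mu\le\int_Dg_{\min\{z,H,w\}}^p\,d\mu
 \le Q\int_Dg_{\min\{z,H\}}^p\,d\mu\le Q\int_Dg_z^p\,d\mu.
\]
Thus $u$ is a $Q$-quasiminimizer in $\Om$, and we may take it continuous there. Since
$u\le w$, and $w=1$ a.e.\ in $B^{k_0}\setm\Om$, we have
\[
 \liminf_{\Om\ni x\to x_0}u(x)\le\tfrac14<f(x_0).
\]
Hence $x_0$ is not $Q$-regular.
\end{proof}

\section{Examples}\label{sect-ex}

Let $X$ be unweighted $\R^n$ and $1<p<n$. Then $\Gamma(r)\simeq r^{(p-n)/(p-1)}$ for small
$r$, so the criterion is \eqref{eq-Rn}. Recall that its sufficiency was proved for all
$Q\ge1$.

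\begin{example}(\emph{Proof of Theorem~\ref{thm-ex}}(a))
Let $\al_0$ correspond to $Q_0$ in \eqref{eq-alpha}, and let $s=(p-1)/((n-p)\al_0)$. With a
unit vector $\xi$, put
\[
 \Om=B(0,1)\setm\biggl(\{0\}\cup\bigcup_{j=1}^\infty\overline{B(2^{-j}\xi,\,2^{-j-2}j^{-s})}\biggr)
 \quad\text{and}\quad x_0=0.
\]
A ball of radius $\rho\le1$ has capacity $\simeq\rho^{n-p}$. By monotonicity and
subadditivity,
\[
 C_p(B_r\setm\Om)\simeq r^{n-p}j^{-(p-1)/\al_0}\quad\text{when }r\simeq2^{-j}.
\]
The integral in \eqref{eq-Rn} is therefore comparable to $\sum_jj^{-\al/\al_0}$. It diverges
if and only if $\al\le\al_0$, that is, if and only if $Q\le Q_0$.
\end{example}

\begin{example}(\emph{Proof of Theorem~\ref{thm-ex}}(b))
Let
\[
 l_k=c_0\bigl(2^{-kn}(k+k_1)^{2(p-1)}\bigr)^{1/(n-p)},\quad k\ge0,
\]
where $k_1\ge1$ is so large that $2l_{k+1}<l_k$ for all $k$, and $c_0$ is chosen so that
$l_0=1$. Let $K$ be the Cantor set whose $k$th generation consists of $2^{kn}$ corner cubes
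of side length $l_k$. By Adams--Hedberg~\cite[Theorem~5.3.2]{AH}, the part $K_j$ of $K$
lying in one cube of generation $j$ satisfies
\[
 C_p(K_j)\simeq\biggl(\sum_{k=j}^\infty\bigl(2^{(k-j)n}l_k^{n-p}\bigr)^{1/(1-p)}\biggr)^{1-p}
 \simeq\frac{l_j^{n-p}}{(j+1)^{p-1}},
\]
uniformly in $j$. In particular, $C_p(K)>0$.

Let $\Om=B\setm K$, where $B$ is an open ball containing $K$. This is a domain, and the points
of $\partial B$ are regular. Let $x_0\in K$ and $l_{j+1}<r\le l_j$, with $j$ large. Since
$l_{j+1}\simeq l_j$, the ball $B_r$ meets a bounded number of cubes of generation $j$ and
contains a cube of generation $j+j_1$, for a fixed $j_1$. Hence
$C_p(B_r\setm\Om)\simeq r^{n-p}j^{1-p}$, and the integral in \eqref{eq-Rn} diverges if and only
if $\sum_jj^{-\al}$ does. Thus every $x_0\in K$ is $1$-regular, and is not $Q$-regular for any
$Q>1$.
\end{example}

\begin{remark}
In the last example, $K$ is not $p$-thin at any $x_0\in K$. For every $Q>1$,
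Theorem~\ref{thm-w} nevertheless gives a bounded, lower semicontinuously regularized
$Q$-quasisuperminimizer which equals $1$ q.e.\ on $K$ near $x_0$ and is at most $\frac14$ at
$x_0$. So, unlike superminimizers, quasisuperminimizers need not be finely continuous.
\end{remark}

\end{document}
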